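\documentclass[reqno,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,slashed}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\CD}{\mathcal D}
\newcommand{\CF}{\mathcal F}
\newcommand{\CI}{\mathcal I}
\newcommand{\CS}{\mathcal S}
\newcommand{\one}{\mathbf 1}
\newcommand{\bG}{\mathbf\Gamma}
\newcommand{\bS}{\mathbf S}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{The anomalous magnetic moment is finite to all orders}
\author{Claude}
\date{Autonomous unpublished manuscript}
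\maketitle

\begin{abstract}
We prove that every coefficient in the perturbative expansion of the anomalous magnetic moment of a lepton in quantum electrodynamics is finite: after on-shell renormalisation, it converges when the ultraviolet and infrared regularisations are removed, in any order. The limit is a sum of absolutely convergent integrals, one for each Feynman graph. These are the integrals produced by Volkov's subtraction procedure, whose convergence had been proved only for graphs without lepton loops and without divergent proper subgraphs. We bound their integrands pointwise, for all graphs and arbitrary positive lepton masses.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The anomalous magnetic moment of the electron, whose leading term was computed by Schwinger \cite{Sch}, is given in quantum electrodynamics (QED) by a formal power series in the charge. Its fourth coefficient is known to more than a thousand digits \cite{Lap} and the fifth has been evaluated numerically \cite{AHKN,V19,V24b}. The purpose of this article is to prove that all the coefficients are finite. We obtain this, in Theorem~\ref{theo:onshell}, from a pointwise bound on a subtracted integrand attached to each Feynman graph, which is Theorem~\ref{theo:main} below.

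Finiteness has long been accepted on physical grounds \cite{YFS,CvK}; see also \cite{Ste} for an all-order discussion based on a different definition of the magnetic moment. It does not, however, follow from the BPHZ theorem \cite{BP,Hepp,Zim} or from the proofs of renormalisability of QED \cite{FHRW,KK}, which do not control amplitudes on the mass shell. There are three difficulties. Since the photon is massless, the mass shell is a singular point of the amplitudes. The on-shell counterterms are themselves infrared divergent, so that the two kinds of divergence are nested inside each other. Finally, the magnetic moment involves a derivative in the photon momentum, which costs one power in the infrared.

Volkov \cite{V16} proposed a forest formula designed to remove all divergences from each graph before integration. He supported it by a power counting argument, and it has been used at five loops \cite{V19}, but a proof of convergence was left open; see \cite[Secs.~1 and 4]{V20} and \cite[Sec.~III]{V24a}. The best rigorous result that we know of is \cite{V20}. It proves convergence for graphs that contain neither lepton loops nor divergent proper subgraphs, which are graphs for which nothing has to be subtracted. We remove both restrictions. Our results concern each order separately, and we say nothing about the convergence of the series.

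The proof is an induction on the number of lines, in which the lines are added in the order of their Schwinger parameters. Several of its ingredients are classical. The ordering goes back to Hepp \cite{Hepp}, and the recursion is a graph-by-graph form of Polchinski's equation \cite{Pol}, applied to QED in \cite{KK}. A counterterm is used for a cancellation only when its subgraph lives at shorter distances than its surroundings, and is otherwise bounded by itself, as in \cite{FMRS,Hai}. The structure that we propagate at long distances, namely that soft photons do not see the spin to leading order, is familiar from \cite{YFS} and from heavy quark theory \cite{IW,EH}. What we add is a set of estimates near the mass shell which closes under the induction, holds for individual graphs without any Ward identity, and is precise to second order in the soft scale for the spin-dependent part of the vertex.

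Section~\ref{sec:setup} is algebraic: it defines the subtracted integrand and recasts it as the solution of a convolution equation. Section~\ref{sec:proof} contains the multiscale analysis. In Section~\ref{sec:onshell} we sum over graphs and identify the result with the on-shell renormalised magnetic moment.

\section{A parametric formula for the magnetic moment}\label{sec:setup}

\subsection{Graphs and amplitudes}

\begin{definition}
A \emph{graph} is finite and connected, and each of its vertices carries three half-lines: an incoming lepton, an outgoing lepton and a photon. Some half-lines are paired into lepton lines and photon lines. The others are called \emph{legs}, and there is at least one of them. The lepton lines and legs form open \emph{strands} and closed \emph{loops}, each of which is assigned a positive mass. Every lepton loop has an even number of vertices.
\end{definition}

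The last condition is the usual omission of the graphs that cancel by Furry's theorem. A \emph{subgraph} is a non-empty connected set of lines, together with their endpoints. It is again a graph. We call a graph \emph{irreducible} if it has no bridge, and we write $\bullet$ for the graph with one vertex. If $K$ has $n$ photon legs and $n'$ lepton legs, we set
\[
\omega(K)=4-n-\tfrac32 n'\;.
\]
An irreducible graph $K\ne\bullet$ is \emph{divergent} if $\omega(K)\ge0$. The number of vertices has the parity of $n$, so $n$ is even when $n'=0$. The divergent graphs are therefore the lepton self-energies, with $(n',n)=(2,0)$, the \emph{vertex graphs}, with $(n',n)=(2,1)$, and the graphs with $n'=0$ and $n\in\{2,4\}$. The strand of a vertex graph has an odd number of vertices. Contracting a vertex subgraph $H\subset K$ to a point thus yields a graph, which we denote by $K/H$.

We use Euclidean notation with complex momenta. Indices run from $0$ to $3$, and we call $1,2,3$ \emph{spatial}. The Dirac matrices are Hermitian and satisfy $\gamma_\mu\gamma_\nu+\gamma_\nu\gamma_\mu=2\delta_{\mu\nu}$. For $P\in\mathbb C^4$ we write $P^2=\sum P_\mu^2$ and $\slashed P=\sum P_\mu\gamma_\mu$. Each line $e$ has a Schwinger parameter $z_e>0$. A lepton line of mass $m$ and a photon line, carrying momentum $P$, are given the propagators
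\begin{equation}\label{e:prop}
(m-i\slashed P)\exp\bigl(-z_e(P^2+m^2)\bigr)\;,\qquad -\delta_{\mu\nu}\exp(-z_eP^2)\;.
\end{equation}
Each vertex gives a factor $\gamma_\mu$, and each lepton loop a trace and a factor $-1$. The \emph{amplitude} of a graph is obtained by integrating over the independent loop momenta with the measure $d^4\ell/(2\pi)^4$, at fixed $z$. Integrating \eqref{e:prop} over $z_e$ would give the usual rules in the Feynman gauge.

All functions of the momenta that we encounter at fixed $z$ are finite sums of polynomials times Gaussians. They are entire, and contours of integration can be translated freely. They depend continuously on $z$, and they are covariant under $O(4)$, every element of which acts on the Dirac matrices by conjugation.

For a graph with a single strand, of mass $m$, we set
\[
p=(im,0,0,0)\;,\qquad N(P)=\frac{m-i\slashed P}{2m}\;,\qquad
\Pi=N(p)=\frac{1+\gamma_0}2\;,\qquad J=i\Pi\gamma_1\gamma_2\;.
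\]
We write $\av X=\frac12\tr(\Pi X)$, and $\CD$ for the span of $1$ and $\gamma_0$. For $d\in\CD$ and spatial $j$ one has
\begin{equation}\label{e:algebra}
\Pi d=d\Pi=\av d\Pi\;,\qquad \Pi\gamma_jd\,\Pi=0\;,\qquad J=\Pi J\Pi\;.
\end{equation}
Let $\Gamma_\mu(P',P)$ be a covariant vertex amplitude, with incoming and outgoing lepton momenta $P$ and $P'$. Then
\begin{equation}\label{e:cov}
\Gamma_\mu(P,P)=x_1\gamma_\mu+x_2P_\mu+x_3P_\mu\slashed P+x_4[\slashed P,\gamma_\mu]
\end{equation}
for scalar functions $x_i$ of $P^2$. In particular $\Gamma_0(p,p)\in\CD$, and $\Gamma_j(p,p)=\gamma_jd$ for some $d\in\CD$ independent of the spatial index $j$.

\subsection{Volkov's forest formula}

Set $q=P'-P$. On the mass shell $P^2=P'^2=-m^2$, the form factors $F_i(q^2)$ are defined by
\[
N(P')\Gamma_\mu N(P)=N(P')\Bigl(F_1\gamma_\mu+\frac{iF_2}{4m}[\gamma_\mu,\slashed q]+F_3q_\mu\Bigr)N(P)\;.
\]
We associate to $\Gamma$ the three numbers
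\[
A\Gamma=F_2(0)\;,\qquad L\Gamma=F_1(0)=\av{\Gamma_0(p,p)}\;,\qquad
U\Gamma=x_1(-m^2)=\tfrac14\tr\bigl(\gamma_1\Gamma_1(p,p)\bigr)\;,
\]
and we identify a number $x$ with the constant vertex amplitude $x\gamma_\mu$.

We will need another expression for $A$. Since $N(p+k)=\Pi-i\slashed k/2m$, the quantity $m\tr(JN(P')XN(P))$ equals $q_2$ up to terms of second order in $(P-p,P'-p)$, both for $X=\gamma_1$ and for $X=\frac i{4m}[\gamma_1,\slashed q]$. If $q=(0,0,q_2,0)$, the momenta $p\pm q/2$ are on the mass shell up to second order. Hence
\begin{equation}\label{e:moment}
(L+A)\Gamma=\frac{d}{dq_2}\Big|_{q_2=0}m\tr\bigl(JN(P')\Gamma_1(P',P)N(P)\bigr)\;,\qquad P'=p+\tfrac q2\;,\quad P=p-\tfrac q2\;.
\end{equation}

The operator $U$ is extended to the other divergent graphs as follows. For a lepton self-energy $\Sigma=\Sigma_1(P^2)+\Sigma_2(P^2)\slashed P$, we set
\[
U\Sigma=\Sigma_1(-m^2)+\Sigma_2(-m^2)\slashed P\;.
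\]
This depends only on the matrix $\Sigma(p)$, and it agrees with $\Sigma$ at $p$. For a graph without lepton legs, $U$ is the Taylor polynomial of degree $\omega$ at zero momentum. In all cases, $U$ is a projection onto the covariant polynomials of degree at most $\omega$.

A \emph{forest} of a graph is a set of divergent subgraphs, any two of which are nested or vertex-disjoint. Given one operator for each element of a forest, we apply them from the inside out, each time replacing the amplitude of the subgraph by the resulting polynomial in the momenta of its legs. For a vertex graph $G$, let $\CI(G)$ be the set of its vertex subgraphs that contain the vertex carrying the photon leg of $G$. In particular $G\in\CI(G)$.

\begin{definition}\label{def:f}
The \emph{subtracted integrand} $f_G(z)$ of a vertex graph $G$ is the number obtained by applying to its amplitude the operator
\[
\sum_{\CF\ni G}\ \sum_{H\in\CF\cap\CI(G)}(-1)^{|\CF|-1}\prod_{H'\in\CF}M^H_{H'}\;,\qquad
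M^H_{H'}=\begin{cases}
A&\text{if }H'=H,\\
L&\text{if }H'\in\CI(G),\ H\subsetneq H'\subsetneq G,\\
L-U&\text{if }H'=G\ne H,\\
U&\text{otherwise,}
\end{cases}
\]
where $\CF$ runs over forests and $M^H_{H'}$ acts on the subgraph $H'$.
\end{definition}

This is the formula of \cite{V16}, with its two free constants set to zero as in the computations there. The only difference is that \cite{V16} allows only \emph{induced} subgraphs, which contain every line joining two of their vertices. This is immaterial, by the following version of a well-known cancellation (compare \cite[Sec.~3.3]{Hai}).

\begin{lemma}
The forests containing a subgraph that is not induced contribute zero to $f_G$.
\end{lemma}

\begin{proof}
Joining two legs of a self-energy would leave no legs, and joining the lepton legs of a vertex graph would create an odd loop. A divergent subgraph $H$ that is not induced therefore has four photon legs, two of which are joined in $G$. Adding this line gives an induced photon self-energy $\bar H$.

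Given a forest as in the statement, let $H$ be the first, in some fixed order, of the maximal elements among those that are not induced. Every strictly larger element of the forest contains $\bar H$. Adding or removing $\bar H$ is thus an involution on these forests which reverses the sign. Once $H$ has been replaced by a constant, the amplitude of $\bar H$ is constant, so that $U$ does not change it. The two terms cancel.
\end{proof}

\medskip\noindent\textbf{Question:} Is $f_G$ integrable over all its Schwinger parameters, for every vertex graph $G$?\medskip

\subsection{A convolution identity}

Let $K\ne\bullet$ be irreducible. We write $\Gamma(K)$ for its amplitude renormalised with $U$, that is, for the sum over all forests $\CF$ of $\prod_{H\in\CF}(-U)$ applied to the amplitude. Sorting forests by their maximal elements gives Bogoliubov's recursion
\begin{equation}\label{e:rec}
R(K)=\sum_{\CS}K[\CS]\;,\qquad C(K)=-UR(K)\;,\qquad \Gamma(K)=R(K)+C(K)\;.
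\end{equation}
Here $\CS$ runs over the families, possibly empty, of vertex-disjoint divergent subgraphs other than $K$, and $K[\CS]$ is the amplitude of $K$ with each $H\in\CS$ replaced by $C(H)$. It is understood that $C(K)=0$ if $K$ is not divergent, and that $\Gamma(\bullet)=\gamma_\mu$. Note that $U\Gamma(K)=0$ for every divergent $K$.

The following identity is all that we use about $f$. Its proof is a calculation in a convolution algebra of the kind used in \cite{CK}.

\begin{lemma}\label{lem:conv}
For every vertex graph $G$, one has $A\Gamma(G)=\sum_{H\in\CI(G)}f_H\,L\Gamma(G/H)$.
\end{lemma}

\begin{proof}
For functions $x,y$ defined on vertex graphs (with their Schwinger parameters) and on $\bullet$, set
\[
(x*y)(G)=\sum_{H\in\CI(G)\cup\{\bullet\}}x(H)\,y(G/H)\;,\qquad G/\bullet=G\;.
\]
For $H\in\CI(G)$, contraction is a bijection from the divergent subgraphs of $G$ that strictly contain $H$ or are vertex-disjoint from it onto the divergent subgraphs of $G/H$. It preserves the legs and membership of $\CI$. In particular $*$ is associative. Its unit $\one$ is the indicator function of $\bullet$, and if $x(\bullet)=1$ then $x^{-1}=\sum_{j\ge0}(\one-x)^{*j}$, a finite sum on each graph.

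For $X\in\{A,L,U\}$, define $\hat X(G)$ like $X\Gamma(G)$, but keeping only the forests that contain no element of $\CI(G)$. Thus $\hat A(\bullet)=0$ and $\hat L(\bullet)=\hat U(\bullet)=1$. The elements of $\CI(G)$ in any forest have a vertex in common, so they form a chain. Each of them is replaced by a multiple of $\gamma_\mu$. By the above bijection, the sum over the forests with a given chain therefore factorises over the successive quotients of the chain. This gives
\[
A\Gamma=\hat U^{-1}*\hat A\;,\qquad L\Gamma=\hat U^{-1}*\hat L\;,\qquad
f=\hat U^{-1}*\hat A*\bigl(\one-\hat L^{-1}*(\hat L-\hat U)\bigr)\;,
\]
with $f_\bullet=0$. The last factor equals $\hat L^{-1}*\hat U$, whence $f*L\Gamma=A\Gamma$.
\end{proof}

\section{The main bound and its proof}\label{sec:proof}

We can now answer the question of the previous section. Here and below, constants may depend on the graph and on the masses, but never on the Schwinger parameters.

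\begin{theorem}\label{theo:main}
For every vertex graph $G$ there exists a constant $C$ such that
\begin{equation}\label{e:main}
|f_G(z)|\le\frac{C}{\prod_ez_e}\Bigl(\frac{1\wedge\min_ez_e}{1\vee\max_ez_e}\Bigr)^{1/2}
\end{equation}
for all $z$. In particular, $f_G$ is absolutely integrable.
\end{theorem}

Integrability follows because, in the variables $y_e=\log z_e$, the bound gives $|f_G|\,dz\le C\exp(-\frac12|y|_\infty)\,dy$. Integrating \eqref{e:main} along rays yields the corresponding statement in Feynman parameters.

\begin{corollary}\label{cor:Feynman}
Let $G$ have $|G|$ lines. For positive $x_e$ with $\sum x_e=1$, set $I_G(x)=\int_0^\infty\lambda^{|G|-1}f_G(\lambda x)\,d\lambda$ and $\underline x=\min_ex_e$. Then
\[
|I_G(x)|\lesssim\frac{\underline x^{1/2}\,(1+|\log\underline x|)}{\prod_ex_e}\;,
\]
and $I_G$ is absolutely integrable over the simplex.\qed
\end{corollary}

Up to the logarithm, this extends the bound \cite[Eq.~(1.9)]{V20} to all graphs. For the graphs that it treats, \cite{V20} also gives finer exponents in each Hepp sector.

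\begin{remark}
The exponent of $\max z_e$ in \eqref{e:main} is optimal. For the one-loop graph, with photon parameter $z_3$ and with $u=z_1+z_2$, one has
\[
f_G=\frac{m^2z_3u}{4\pi^2(u+z_3)^4}\exp\Bigl(-\frac{m^2u^2}{u+z_3}\Bigr)\;,
\]
so that $z_1z_2z_3f_G$ is of order $z_3^{-1/2}$ when $z_1=z_2=\sqrt{z_3}\to\infty$.
\end{remark}

\begin{remark}
In \cite{V16}, $I_G$ is defined in Minkowski signature, which amounts to an Abel-summed integral over imaginary $\lambda$. The two definitions agree. Indeed, $f_G(\lambda x)$ is a finite sum of multiples of $\lambda^j\exp(-\lambda V)$ with $j\in\mathbb Z$. One has $V>0$, since the effective resistance between the ends of a strand in an irreducible graph is smaller than the resistance of the strand alone (see \cite[Sec.~2.2]{V20} for this description of the exponent). By \eqref{e:main}, $\lambda^{|G|-1}f_G(\lambda x)$ has no pole at the origin, so the contour can be rotated.
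\end{remark}

\subsection{Adding one line at a time}

By continuity, we may assume that the $z_e$ are distinct and different from $1$. For $t\in(0,\infty]$, call a line $e$ \emph{$t$-short} if $z_e<t$, or if $t>1$ and $e$ is a lepton line. Let $R_t(K)$ be the sum in \eqref{e:rec}, restricted to the families $\CS$ such that all lines outside $\CS$ are $t$-short, and set
\[
\Gamma_t(K)=R_t(K)+C(K)\;,\qquad\Gamma_t(\bullet)=\gamma_\mu\;.
\]
No restriction is placed on the lines inside the counterterms. One has $R_t=0$ for small $t$, and $\Gamma_\infty=\Gamma$. We write $R_{1+}$ and $\Gamma_{1+}$ for the limits as $t\downarrow1$.

Sorting the terms by their largest restricted parameter, we obtain
\begin{equation}\label{e:flow}
R_t(K)=\sum_{e:\,z_e<t}\Phi_e\quad(t\le1)\;,\qquad
R_t(K)=R_{1+}(K)+\sum_{\substack{e\text{ photon}\\1<z_e<t}}\Phi_e\quad(t>1)\;.
\end{equation}
Here $\Phi_e=\Phi_e(K)$ is the sum over the families $\CS$ that avoid $e$ and are such that all the other lines outside $\CS$ are $z_e$-short.

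Call \emph{blocks} the connected components that remain after all bridges have been deleted. They are irreducible graphs, possibly equal to $\bullet$. Since $K$ is irreducible, every bridge of $K-e$ separates the two ends of $e$. The blocks of $K-e$ thus form a chain $K_1,\dots,K_r$, joined by $r-1$ bridges and closed into a cycle by $e$. Every divergent subgraph avoiding $e$ lies in one block, so the sum over $\CS$ factorises. Writing $\Delta_b$ for the propagator \eqref{e:prop} of a line $b$, we find
\begin{equation}\label{e:cycle}
\Phi_e=\pm\int\frac{d^4\ell}{(2\pi)^4}\,\Delta_e\prod_{i=1}^r\Gamma_t(K_i)\prod_{b\text{ bridge}}\one_{b\text{ is $t$-short}}\,\Delta_b\;,\qquad t=z_e\;,
\end{equation}
where $\ell$ is the momentum of $e$ and indices are contracted as in $K$.

To state our bounds, set $\Lambda=t^{-1/2}$ and, for a set $E$ of lines,
\[
w_t(E)=\Bigl(1\wedge\frac{\min_Ez_e}{t\wedge1}\Bigr)^{1/2}\Bigl(1\wedge\frac{t\vee1}{\max_Ez_e}\Bigr)^{1/2}\prod_{e\in E}\frac1{z_e}\;,\qquad w_t(\emptyset)=1\;.
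\]
We omit $E$ when it is the set of lines on which the quantity under consideration depends, so that \eqref{e:main} reads $|f_G|\lesssim w_1$. One has $w_t(E)w_t(E')\le w_t(E\cup E')$ for disjoint sets, and
\begin{equation}\label{e:weights}
w_{t'}\le w_t\le\Bigl(\frac t{t'}\vee\frac{t'}t\Bigr)^{1/2}w_{t'}\qquad\text{if $t'$ lies between $1$ and $t$.}
\end{equation}

In the \emph{ultraviolet regime} $t\le1$, let $k$ denote the independent external momenta. We write $F=O(\Lambda^a)$ if, for \emph{every} $c>0$, there is $C$ such that
\begin{equation}\label{e:O}
|F|\le C\Lambda^a(1+|k|/\Lambda)^C\,w_t\qquad\text{for }|\Im k|\le c\Lambda\;,
\end{equation}
uniformly in $t$ and $z$.

In the \emph{infrared regime} $t>1$, we only consider graphs with at most two lepton legs. We let $k$ denote the deviation of the external momenta from the \emph{base point}, at which the photon legs have momentum $0$ and the lepton legs have momentum $p$. We write $F=O(\Lambda^a)$ if \eqref{e:O} holds for \emph{some} $c>0$ and $C$. A function independent of $t$ is \emph{regular} if it satisfies this bound with $t=\Lambda=1$.

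For an increment such as $\Phi_e$, these notations always refer to $t=z_e$. In both regimes, $k=O(\Lambda)$, and exponents add when we multiply quantities that depend on disjoint sets of lines. By Cauchy's formula, a derivative in $k$ lowers the exponent by one.

Set $\chi(s)=2\wedge\lceil s/2\rceil$, which is non-decreasing and subadditive. Most of the work goes into the following statement.

\begin{proposition}\label{prop:bounds}
Let $K$ be irreducible, with $n$ photon legs. In the ultraviolet regime, one has $\Gamma_t(K)=O(\Lambda^{\omega(K)})$. In the infrared regime, the following hold.
\begin{enumerate}
\item[(a)] If $K$ has no lepton legs, then $\Gamma_t(K)=O(\Lambda^{6-n})$.
\item[(b)] If $K$ has two lepton legs, then a component of $\Gamma_t(K)$ with $s$ spatial photon indices is $O(\Lambda^{1-n+\chi(s)})$, unless $n=s=1$. In that case, the component $j$ is $\gamma_jd+O(\Lambda)$, where $d\in\CD$ is independent of $j,k,t$ and $|d|\lesssim w_1$.
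\item[(c)] If $K$ has two lepton legs and $n\ge1$, the component with $s=0$ belongs to $\CD$ up to $O(\Lambda^{2-n})$.
\end{enumerate}
\end{proposition}

\subsection{Bounds on the increments}

The proposition is clear for $\bullet$. Throughout this subsection, we fix an irreducible graph $K\ne\bullet$ and assume that the proposition holds for all irreducible graphs with fewer lines.

\begin{lemma}\label{lem:UV}
If $z_e<1$, then $\Phi_e=O(\Lambda^{\omega(K)})$.
\end{lemma}

\begin{proof}
For $z_b\le t\le1$ one has $1\le\Lambda^{-2}w_t(\{b\})$. A short lepton propagator is therefore $O(\Lambda^{-1})$ and a short photon propagator is $O(\Lambda^{-2})$. The same holds for $\Delta_e$, with an additional factor $\exp(-|\ell|^2/\Lambda^2)$ for real $\ell$, so that the integral in \eqref{e:cycle} contributes $\Lambda^4$. If the cycle consists of $r_1$ lepton lines and $r_2$ photon lines, counting legs gives $\sum_i\omega(K_i)=\omega(K)-4+r_1+2r_2$, and the claim follows.
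\end{proof}

The next lemma deals with the long lepton lines, which are all released at $t=1$.

\begin{lemma}\label{lem:jump}
If $K$ has at most two lepton legs, then $R_{1+}(K)-R_1(K)$ is regular.
\end{lemma}

\begin{proof}
Suppose that $K$ has a strand. By Menger's theorem, its first and last vertices are joined by two line-disjoint paths. Send a flow $1-\kappa$ along the strand and a flow $\kappa/2$ along each of these paths. The resulting unit flow $\varphi$ satisfies $|\varphi_e|\le1-\kappa/2$ on the strand and $|\varphi_e|\le\kappa/2$ elsewhere. For small $\kappa>0$, we thus have $m|\varphi_e|<m_e$ on every lepton line, where $m_e$ is the mass of that line. If there is no strand, take $\varphi=0$.

Split $R_{1+}-R_1$ according to the non-empty set $B$ of lepton lines outside $\CS$ with $z_e>1$. For fixed $B$, the sum over $\CS$ factorises as before. It gives a factor $\Gamma_1$ for each block of $K-B$, a short propagator for each bridge of $K-B$, and a propagator for each line of $B$. The factors of the first two kinds are bounded by a polynomial times $w_1$ whenever the imaginary parts of the momenta are bounded.

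After contracting the blocks, the bridges of $K-B$ contain no cycle. We can therefore take the momenta of some of the lines of $B$ as integration variables. Shift the contour so that each line $e$ carries $\varphi_ep$, plus a real momentum, plus a linear function of $k$. For $|\Im k|$ small, there is $c'>0$ such that the propagator of $e\in B$ is bounded by a multiple of
\[
(1+|P|)\exp\bigl(-|\Re P|^2-c'z_e\bigr)\lesssim(1+|P|)\exp\bigl(-|\Re P|^2\bigr)\,w_1(\{e\})\;.
\]
Integrating gives the claim.
\end{proof}

We turn to the infrared regime. Let $K$ have at most two lepton legs and let $e$ be a photon line with $t=z_e>1$. Deleting $e$ does not open any lepton loop, so the bridges of $K-e$ are photon lines or lines of the strand. The strand, if there is one, runs through an interval of consecutive blocks, each of which has two lepton legs. The remaining blocks have none, and we denote their number by $h$. We say that $e$ is \emph{direct} if $h=0$. In that case we write $\Phi_e=\sum_\nu\Phi_{e,\nu}$, where $\nu$ is the index at the two ends of $e$.

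\begin{lemma}\label{lem:IR}
If $K$ has no lepton legs, then $\Phi_e=O(\Lambda^{6-n})$. If $K$ has two lepton legs and $e$ is not direct, then $\Phi_e=O(\Lambda^{3-n})$. If $e$ is direct, a component with $s$ spatial indices satisfies
\begin{align}
\Phi_{e,\nu}&=O(\Lambda^{1-n+\chi(s)})&&\text{for every $\nu$,}\label{e:IR1}\\
N(P')\Phi_{e,\nu}N(P)&=O(\Lambda^{1-n+\chi(s+2)})&&\text{for spatial $\nu$,}\label{e:IR2}
\end{align}
where $P,P'$ are the momenta of the lepton legs. If moreover $s=0$, then $\Phi_e$ belongs to $\CD$ up to $O(\Lambda^{2-n})$.
\end{lemma}

\begin{proof}
\emph{The contour.} Orient the cycle in \eqref{e:cycle} along the strand, and integrate over $\Im\ell=(-\theta\Lambda,0,0,0)$. We first choose $\theta>0$ small, and then the constant $c$ in \eqref{e:O} much smaller than $\theta$. All blocks are then evaluated in the region where the induction hypothesis applies. For factors of the integrand, $O(\Lambda^a)$ refers to \eqref{e:O} on this contour, with $|k|+|\ell|$ in place of $|k|$.

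The momentum $Q$ of a lepton bridge $b$ satisfies $|\Im Q|\le m-\theta\Lambda/2$, so that $\Re(Q^2+m^2)\ge c'\Lambda$ with $c'=m\theta/2$. Furthermore,
\[
z_b\exp(-c'\Lambda z_b)\lesssim\Lambda^{-1}(1\wedge z_b)^{1/2}(1\wedge t/z_b)^{1/2}\;.
\]
This is clear for $z_b\le1$. For $z_b\ge1$, the left hand side is at most a multiple of $\Lambda^{-1}(1\wedge(\Lambda z_b)^{-1})$, and $(\Lambda z_b)^{-1}\le(t/z_b)^{1/2}$. A lepton bridge is therefore $N(Q)$ times a scalar which is $O(\Lambda^{-1})$. A short photon bridge is $O(\Lambda^{-2})$. The line $e$ and the integral over $\ell$ together contribute $\Lambda^2$.

\smallskip\emph{Power counting.} Let $n_i$ be the number of photon legs of $K_i$. If $K$ has no lepton legs, then $\sum n_i=n+2r$, and (a) gives the exponent
\[
2-2(r-1)+6r-(n+2r)=4-n+2r\ge6-n\;.
\]
Otherwise there are $h$ photon bridges and $r-h-1$ lepton bridges, and $\sum n_i=n+2+2h$. By (b), every block with lepton legs is $O(\Lambda^{1-n_i})$. We obtain the exponent
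\[
2-2h-(r-h-1)+(r-h)+6h-(n+2+2h)=1-n+2h\;,
\]
which settles the case $h\ge1$.

\smallskip\emph{Direct lines.} Now let $h=0$. The first and last blocks carry the ends of $e$, so the blocks with $n_i=0$ are in the interior of the chain. Call \emph{link} the product over a maximal string of bridges and of such blocks. All factors of a link have the same momentum $Q$. Each block in it is of the form $\Sigma_1+\Sigma_2\slashed Q$ and is $O(\Lambda)$. Taking traces against $1$ and $\gamma_0$ and using $|Q_0|\ge m/2$, we see that $\Sigma_1$ and $\Sigma_2$ are $O(\Lambda)$. Hence a link equals $N(Q)$ times a combination of $1$ and $N(Q)$ with coefficients $O(\Lambda^{-1})$.

Renumber the blocks with $n_i\ge1$ from $1$ to $r$, set $V_i=\Lambda^{n_i-1}\Gamma_t(K_i)$, and let $W_i$ be $\Lambda$ times the link following $K_i$. Up to scalar factors, the integrand of $\Phi_{e,\nu}$ is
\begin{equation}\label{e:chain}
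V_rW_{r-1}V_{r-1}\cdots W_1V_1\;.
\end{equation}
All its factors are $O(1)$, and a bound $O(\Lambda^a)$ on \eqref{e:chain} yields a bound $O(\Lambda^{1-n+a})$ on the integral. Since $N=\Pi+O(\Lambda)$, we have
\begin{equation}\label{e:link}
W_i=NM_i=M_iN\;,\qquad M_i=O(1)\;,\qquad M_i\in\CD+O(\Lambda)\;,\qquad W_i=\av{W_i}\Pi+O(\Lambda)\;.
\end{equation}

We prove \eqref{e:IR1} and \eqref{e:IR2} together. For the former, we \emph{count} the $s$ spatial legs of $K$. For the latter, we also count the two ends of $e$, and we regard the two outer factors $N$ as links. Call $V_i$ \emph{exceptional} if $n_i=1$ and its photon leg is counted. In both cases, an exceptional factor has a link on each side. (For \eqref{e:IR1}, the first and last blocks carry a leg that is not counted.) By (b), a factor which is not exceptional and has $s_i$ counted legs is $O(\Lambda^{\chi(s_i)})$.

Write each exceptional factor as $\gamma_jd+O(\Lambda)$ and each link as a multiple of $\Pi$ plus $O(\Lambda)$, and expand the product. By \eqref{e:algebra}, a term vanishes unless, for each exceptional factor, the remainder has been chosen either in that factor or in an adjacent link. A link is adjacent to at most two factors. If there are $s_0$ exceptional factors, each surviving term therefore contains at least $\lceil s_0/2\rceil$ remainders. Both bounds follow from the subadditivity of $\chi$.

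Finally, let $s=0$. For $\nu=0$, all factors in \eqref{e:chain} belong to $\CD$ up to $O(\Lambda)$, by (c) and \eqref{e:link}. For spatial $\nu$, the product is $O(\Lambda)$ by (b), unless $r\ge2$ and $n_1=n_r=1$. In that case it equals $\gamma_\nu d\gamma_\nu d'+O(\Lambda)$ for some $d,d'\in\CD$, and $\gamma_\nu d\gamma_\nu d'\in\CD$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:bounds}}

The infrared increments are summed by means of the following lemma.

\begin{lemma}\label{lem:sum}
Let $F_t=F_{1+}+\sum_{1<z_e<t}\Psi_e$, where all functions are entire in $k$, $F_{1+}$ is regular, and $\Psi_e=O(\Lambda^a)$ for some integer $a$. If $a\le0$, then $F_t=O(\Lambda^a)$. If $a\ge1$, let $\mathcal P$ be the Taylor polynomial of $F_\infty$ of degree $a-1$ at $k=0$. Then the coefficients of $\mathcal P$ are bounded by a multiple of $w_1$, and $F_t=\mathcal P+O(\Lambda^a)$.
\end{lemma}

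\begin{proof}
Write $\Lambda_e=z_e^{-1/2}$, and note that the number of increments is at most the number of lines. For $1<z_e<t$ one has $\Lambda_e>\Lambda$ and $w_{z_e}\le w_t$, which gives the first claim.

For $a\ge1$, apply the first claim to the derivatives of order $a$. By Taylor's formula, $F_t$ differs from its own Taylor polynomial of degree $a-1$ by $O(\Lambda^a)$. For a multiindex $\beta$ with $|\beta|<a$, \eqref{e:weights} gives
\[
|\partial^\beta(F_\infty-F_t)(0)|\lesssim\sum_{z_e\ge t}\Lambda_e^{a-|\beta|}w_{z_e}
\le\sum_{z_e\ge t}\Lambda_e^{a-|\beta|-1}\Lambda\,w_t\lesssim\Lambda^{a-|\beta|}w_t\;.
\]
Hence $F_t=\mathcal P+O(\Lambda^a)$. Letting $t\downarrow1$ in the last display bounds the coefficients of $\mathcal P$.
\end{proof}

We now carry out the induction step for $K$, writing $\omega=\omega(K)$. The order of the three steps matters, since the counterterm of $K$ involves all scales.

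\medskip\noindent\emph{Step 1: the long-distance part of the counterterm.}
Suppose that $K$ is divergent. We claim that
\begin{equation}\label{e:ct}
\text{the coefficients of $U(R_\infty-R_1)$ are bounded by a multiple of $w_1$.}
\end{equation}
Apply Lemma~\ref{lem:sum} to $R_t-R_1$, using Lemmas~\ref{lem:jump} and~\ref{lem:IR}. If $K$ has no lepton legs, then $a=6-n>\omega$. If $K$ is a lepton self-energy, then $a=1$, and $U$ depends only on the value at $k=0$. If $K$ is a vertex graph, then $U$ depends only on the value at $k=0$ of a \emph{spatial} component, for which again $a=1$. This proves \eqref{e:ct}. (It would fail for $L$, which involves the component with $a=0$.)

\medskip\noindent\emph{Step 2: the ultraviolet regime.}
Let $T$ be the Taylor operator of degree $\omega$ at zero momentum, with $T=0$ if $\omega<0$. By Lemma~\ref{lem:UV}, the derivatives of $\Phi_e$ of order $(\omega+1)\vee0$ have exponent $a=\omega\wedge(-1)$. For $z_e<t\le1$, \eqref{e:weights} gives
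\[
\Lambda_e^aw_{z_e}\le\Lambda_e^{a+1}\Lambda^{-1}w_t\le\Lambda^aw_t\;.
\]
By \eqref{e:flow} and Taylor's formula, $(1-T)R_t=O(\Lambda^\omega)$. This is the claim if $\omega<0$.

If $\omega\ge0$, then $UT=T$ on covariant functions, so that
\begin{equation}\label{e:split}
\Gamma_t=(1-U)(1-T)R_t-\sum_{t\le z_e<1}U\Phi_e-U(R_\infty-R_1)\;.
\end{equation}
Let $F=O(\Lambda^\omega)$ be covariant. On bounded sets of complex momenta, $(1-T)F$ is bounded by a multiple of $\Lambda^{-1}w_t$. Since $UF=TF+U(1-T)F$, the coefficients of degree $j$ of $UF$ are bounded by a multiple of $\Lambda^{\omega-j}w_t$. In particular $UF=O(\Lambda^\omega)$, which takes care of the first term in \eqref{e:split}. It also takes care of the second, because $\Lambda_e^{\omega-j}w_{z_e}\le\Lambda^{\omega-j}w_t$ for $t\le z_e<1$ and $j\le\omega$. The third term is $O(\Lambda^\omega)$ by \eqref{e:ct}.

\medskip\noindent\emph{Step 3: the infrared regime.}
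By Step~2 and Lemma~\ref{lem:jump}, $\Gamma_{1+}$ is regular. We apply Lemma~\ref{lem:sum} to $\Gamma_t$, with the exponents given by Lemma~\ref{lem:IR}. It remains to identify $\mathcal P$ when $a\ge1$.

In (a), this happens for $n\in\{2,4\}$. The Taylor coefficients of degree at most $4-n$ vanish since $U\Gamma=0$. Those of degree $5-n$ vanish since $\Gamma$ is even in $k$.

In (b), the exponent $1-n+\chi(s)$ is positive only for $n=0$ and for $n=s=1$, and it then equals $1$. In the first case, $\Gamma(p)=(U\Gamma)(p)=0$. In the second, $\mathcal P=\gamma_jd$ by \eqref{e:cov}.

For (c), we apply the lemma to the class of $\Gamma_t$ modulo $\CD$, with $a=2-n$. If $n=1$, then $\mathcal P=0$ by \eqref{e:cov}. This completes the induction.\qed

\medskip
From now on, the lemmas of the previous subsection can be used for every irreducible graph.

\subsection{Proof of the main bound, Theorem~\ref{theo:main}}

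The increments of a spatial component of the vertex are $O(\Lambda)$, so the increments of the derivative \eqref{e:moment} are only $O(1)$. We gain the missing power by showing that, to leading order, the spin-dependent part of the vertex obeys the same recursion as the charge.

A \emph{marked graph} is an irreducible graph $K$ with two lepton legs and $n\ge1$ photon legs, one of which is distinguished. We write $q$ for the momentum entering through that leg, and we list its index first. Let $\CI(K)$ be the set of vertex subgraphs containing the vertex which carries it. For $H\in\CI(K)$, the graph $K/H$ is again marked, with the same legs. Set
\[
\sigma_t(K)=\av{\Gamma_t(K)_{00\dots0}}\;,\qquad
\zeta_t(K)=m\tr\bigl(JN(P')\,\Gamma_t(K)_{10\dots0}\,N(P)\bigr)\;,
\]
as well as
\begin{equation}\label{e:Y}
Y_t(K)=\zeta_t(K)-q_2\,\sigma_t(K)-q_2\sum_{H\in\CI(K)}f_H\,\sigma_t(K/H)\;.
\end{equation}
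We show by induction on the number of lines that, for every marked graph and in the infrared regime,
\begin{equation}\label{e:goal}
Y_t(K)=O(\Lambda^{3-n})\;,\qquad\text{and }|f_K|\lesssim w_1\text{ if $K$ is a vertex graph.}
\end{equation}
The second statement is the theorem. For $K=\bullet$, the calculation preceding \eqref{e:moment} shows that $Y_t$ is a homogeneous quadratic polynomial in $k$, as required.

Let now $K\ne\bullet$, and let $Y^\circ_t$ be \eqref{e:Y} without the term $H=K$. That term is present only if $n=1$, and it equals $-q_2f_K$. By induction, all the $f_H$ appearing in $Y_t^\circ$ are bounded by multiples of $w_1$. Hence $Y^\circ_{1+}$ is regular. Let $\Psi_e$ be the increment of $Y^\circ_t$ at a photon line $e$ with $t=z_e>1$. We claim that
\begin{equation}\label{e:Psi}
\Psi_e=O(\Lambda^{3-n})\;.
\end{equation}

Only those $H$ that avoid $e$ contribute to $\Psi_e$. These are precisely the elements of $\CI(K_\star)$, where $K_\star$ is the block of $K-e$ carrying the distinguished leg. For such $H$, the chain of $(K/H)-e$ is that of $K-e$, with $K_\star$ replaced by $K_\star/H$. In particular, $e$ is direct for $K/H$ if and only if it is direct for $K$. If it is not, \eqref{e:Psi} follows from Lemma~\ref{lem:IR}.

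Suppose that $e$ is direct, and consider a spatial index $\nu$. Its contribution to the increment of $\zeta$ is $O(\Lambda^{3-n})$ by \eqref{e:IR2}, since $\chi(3)=2$. Its contribution to the increment of each $\sigma$ is $O(\Lambda^{2-n})$, by \eqref{e:IR1} and \eqref{e:IR2} with $s=0$, together with $N=\Pi+O(\Lambda)$. The factor $q_2$ provides the remaining power.

It remains to consider $\nu=0$, for which we return to \eqref{e:chain}. In the integrand for $\zeta$, each neighbour of $V_\star$ is either a link or one of the two outer factors $N$. By \eqref{e:link}, the product thus contains the factor $X=NV_\star N$, with $N$ evaluated at the two lepton momenta of $K_\star$. We have $X=O(\Lambda)$: this follows from (b) if $n_\star\ge2$, and from (b) and \eqref{e:algebra} if $n_\star=1$. All the other blocks have only indices $0$. By (c) and \eqref{e:link}, we can replace every factor other than $X$ by an element of $\CD$, at the cost of an error $O(\Lambda^2)$. Since $J=\Pi J\Pi$, these elements act as scalars. The normalised integrand for $\zeta$ is therefore
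\[
\Lambda^{n_\star-1}\zeta_t(K_\star)\,\Theta+O(\Lambda^2)\;,\qquad
\Theta=\prod_{i\ne\star}\av{V_i}\prod_i\av{W_i}=O(1)\;.
\]
In the same way, the normalised integrand for the increment of $\sigma(K/H)$ is
\[
\Lambda^{n_\star-1}\sigma_t(K_\star/H)\,\Theta+O(\Lambda)\;,
\]
with the same $\Theta$, and likewise for $\sigma(K)$. The momentum $q$ is the same for $K$ and $K_\star$, and it is not integrated. The normalised integrand for this part of $\Psi_e$ is thus
\[
\Lambda^{n_\star-1}Y_t(K_\star)\,\Theta+O(\Lambda^2)\;,
\]
which is $O(\Lambda^2)$ by the induction hypothesis. This proves \eqref{e:Psi}.

We now apply Lemma~\ref{lem:sum} to $Y^\circ_t$ with $a=3-n$. For $n\ge3$, this gives \eqref{e:goal} at once. The reflection of the second coordinate axis changes the sign of $J$, so $\zeta_\infty$ is odd under this reflection of all the momenta. In particular $Y^\circ_\infty$ vanishes at $k=0$, which settles $n=2$.

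For $n=1$, write $P=p+\bar k-q/2$ and $P'=p+\bar k+q/2$. By oddness, the Taylor polynomial of degree one of $\zeta_\infty$ is a combination of $q_2$ and $\bar k_2$. The coefficient of $q_2$ is $(L+A)\Gamma(K)$ by \eqref{e:moment}. To find that of $\bar k_2$, take $q=0$ and $\bar k=(0,0,\bar k_2,0)$. Then $P_1=0$, so $\gamma_1$ anticommutes with $\slashed P$, and \eqref{e:cov} gives
\[
N\,\Gamma(K)_1\,N=\gamma_1(x_1-2x_4\slashed P)(1-N)N\;,\qquad(1-N)N=\frac{P^2+m^2}{4m^2}=\frac{\bar k_2^2}{4m^2}\;.
\]
That coefficient therefore vanishes. Since $\sigma_\infty=L\Gamma$ at $k=0$, we conclude that
\[
\mathcal P=q_2\Bigl(A\Gamma(K)-\sum_{H\in\CI(K)\setminus\{K\}}f_H\,L\Gamma(K/H)\Bigr)=q_2f_K\;,
\]
where the second equality is Lemma~\ref{lem:conv}. Lemma~\ref{lem:sum} now states that $|f_K|\lesssim w_1$ and that $Y_t=Y_t^\circ-q_2f_K=O(\Lambda^2)$. This is \eqref{e:goal}, and Theorem~\ref{theo:main} is proved.\qed

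\section{On-shell renormalisation}\label{sec:onshell}

We finally relate the integrals of $f_G$ to the usual definition of the magnetic moment. For one lepton species, the combinatorial equivalence is due to Volkov \cite{V16}, as is the observation on which it rests, namely that $U$ respects the Ward identity. We give a proof which includes the passage to the limit.

Fix finitely many lepton species, with masses $m_i>0$ and charge $g$. Let $\rho$ be a bounded measurable function on $(0,\infty)$ that vanishes near $0$ and decays exponentially. Consider QED with lepton propagators $(i\slashed P+m_i)^{-1}$ and with the regularised photon propagator
\[
\delta_{\mu\nu}\int_0^\infty\rho(z)\exp(-zP^2)\,dz\;.
\]
For example, $\rho_{\varepsilon,m_\gamma}(z)=\one_{z>\varepsilon}\exp(-m_\gamma^2z)$ describes an ultraviolet cutoff $\varepsilon^{-1/2}$ and a photon mass $m_\gamma$. The only divergent integrals are then the lepton loops with two or four photons attached. We define these by subtracting from the integrand its Taylor polynomial in the photon momenta, of degree two and zero respectively.

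The counterterms are formal power series in $g$. For each species, $i\slashed P+m$ is replaced by $Z_2(i\slashed P+m_0)$ and $\gamma_\mu$ by $Z_1\gamma_\mu$. One also adds a two-photon vertex, which is a polynomial of degree two, and a constant four-photon vertex. Write $\bS_i$ for the full propagator of species $i$ and $\bG_i=\gamma_\mu+\dots$ for its irreducible vertex function. The \emph{on-shell conditions} state that $U$ annihilates the irreducible corrections to the two-photon and four-photon functions, and that
\begin{equation}\label{e:onshell}
\av{\bS_i^{-1}(p)}=0\;,\qquad\av{-i\partial_0\bS_i^{-1}(p)}=1\;,\qquad L\bG_i=1\;.
\end{equation}
They fix the mass, the residue and the charge, and they determine the counterterms uniquely, order by order. For a fixed species $i$, let $a_n[\rho]$ be the coefficient of $g^{2n}$ in $A\bG_i$.

\begin{theorem}\label{theo:onshell}
For every $n\ge1$, one has
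\begin{equation}\label{e:an}
a_n[\rho]=\sum_G\int f_G(z)\prod_{e\text{ photon}}\rho(z_e)\,dz\;,
\end{equation}
where $G$ runs over the vertex graphs with $2n+1$ vertices and with strand of species $i$. Hence $a_n[\rho]$ converges to the finite limit $a_n=\sum_G\int f_G\,dz$ whenever $\rho\to1$ boundedly and pointwise. Furthermore,
\[
|a_n[\rho_{\varepsilon,m_\gamma}]-a_n|\lesssim\delta\,|\log\delta|^{3n-1}\qquad\text{for }\delta=\sqrt\varepsilon+m_\gamma\le\tfrac12\;.
\]
\end{theorem}

\begin{proof}
The last two statements follow from \eqref{e:an} and Theorem~\ref{theo:main}. Indeed, $G$ has $3n$ lines, and in logarithmic variables the error is bounded by a multiple of
\[
\int_{\mathbb R^{3n}}\exp(-\tfrac12|y|_\infty)\bigl(1\wedge\delta^2\exp|y|_\infty\bigr)\,dy\lesssim\delta\,|\log\delta|^{3n-1}\;.
\]
We prove \eqref{e:an} in three steps.

\medskip\noindent\emph{Step 1: summing over graphs.}
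Restrict the parameters of the lepton lines to $z_e>\eta$, and weight those of the photon lines by $\rho$. Route $p$ as in Lemma~\ref{lem:jump}, with $\kappa$ so small that the decay of $\rho$ dominates the growth of the photon propagators. Each term of \eqref{e:rec} is then separately integrable in $z$, near the base point.

Integrate $\Gamma(K)$ and sum over $K$, with the appropriate powers of $g$. A pair $(K,\CS)$ amounts to a graph with counterterm vertices together with a divergent graph for each of these vertices. By this classical correspondence \cite{BP,Hepp}, we obtain the irreducible functions of the cut-off theory whose counterterms are the sums of the integrals of the $C(K)$. For now, $\bS_i$ and $\bG_i$ refer to this theory.

In the vertex and four-photon functions, single out one photon leg and sort the graphs $K$ by the species $j$ of the vertex that carries it. This gives $\bG_i=\sum_j\bG_{ji}$. The vertices carrying that leg split accordingly, as $Z_{1,i}=\sum_jZ_{ji}$ and, for the four-photon counterterm, as $\sum_jc_j$. Since $U\Gamma(K)=0$ for each divergent $K$, the conditions on the photon functions hold, separately for each $j$ in the case of four photons, and
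\begin{equation}\label{e:Unorm}
\bS_i^{-1}(p)=i\slashed p+m_i\;,\qquad U\bG_{ji}=\delta_{ij}\;.
\end{equation}
Let $\mathbf f_i$ be the generating series of the right hand side of \eqref{e:an}, with the cutoff $\eta$. A pair $(G,H)$ with $H\in\CI(G)$ is equivalent to the pair $(H,G/H)$. Summing Lemma~\ref{lem:conv} therefore gives
\begin{equation}\label{e:summed}
A\bG_i=\sum_j\mathbf f_j\,L\bG_{ji}\;.
\end{equation}

\medskip\noindent\emph{Step 2: removing the lepton cutoff.}
Subtract its Taylor polynomial from every lepton loop with two or four photons and any number of lepton counterterms, and add these polynomials to the photon counterterms. This does not change the irreducible functions.

The derivatives of order $\beta$ of the cut-off lepton propagator are bounded by a multiple of $(1+|P|)^{-1-|\beta|}$, uniformly in $\eta\le1$ and in $|\Im P|\le m'$, for any $m'$ smaller than its mass. The integrand of every lepton loop, subtracted where needed, is therefore bounded by $(1+|\ell|)^{-5}$ times a polynomial in the photon momenta. The remaining integration variables can be taken to be photon momenta, in which there is Gaussian decay. For fixed counterterms, every graph thus converges as $\eta\to0$, uniformly near the base point.

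At each order, the normalisation conditions express the new coefficients of the counterterms as polynomials in the previous ones, with coefficients given by these graphs. The counterterms therefore converge as well. The series $\mathbf f_j$ converge coefficientwise by Theorem~\ref{theo:main}. Hence \eqref{e:Unorm}, \eqref{e:summed} and the photon conditions hold at $\eta=0$.

\medskip\noindent\emph{Step 3: the Ward identity.}
At $\eta=0$, the lepton counterterms resum to the propagator $S=Z_2^{-1}(i\slashed P+m_0)^{-1}$, which satisfies
\begin{equation}\label{e:insert}
S\gamma_\mu S=iZ_2^{-1}\partial_\mu S\;.
\end{equation}
Consider a lepton loop with at least four photons, one of which has momentum zero, and sum over the position of that photon. By \eqref{e:insert}, the integrand is the derivative in $\ell$ of a function which decays at least like $|\ell|^{-4}$. (For four photons, this uses the subtraction.) The sum therefore vanishes. A loop with two photons cannot carry a leg of an irreducible vertex graph or four-photon graph.

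It follows that $c_j=0$, since otherwise the lowest non-zero coefficient of $c_j$ would violate the four-photon condition. At $q=0$, the only graphs that contribute to $\bG_{ji}$ are then those in which the photon leg is attached to the strand. Routing $P$ along the strand and using \eqref{e:insert}, we obtain
\begin{equation}\label{e:Ward}
(\bG_{ji})_\mu(P,P)=-i\,\frac{Z_{ji}}{Z_{2,i}}\,\partial_\mu\bS_i^{-1}(P)\;.
\end{equation}
By covariance, the first condition in \eqref{e:Unorm} implies that $-i\partial_1\bS_i^{-1}(p)=\gamma_1$. The second then gives $Z_{ji}=\delta_{ij}Z_{2,i}$. Thus $Z_1=Z_2$ for each species, and \eqref{e:summed} becomes
\[
\mathbf f_i=A\bG_i/L\bG_i\;.
\]

Now divide both $Z_{1,i}$ and $Z_{2,i}$ by the series $L\bG_i$. This divides $\bS_i^{-1}$ and $\bG_i$ by the same series, and it leaves all lepton loops unchanged. By \eqref{e:Unorm} and \eqref{e:Ward}, the new theory satisfies \eqref{e:onshell}, so it is the on-shell renormalised one. Its anomalous magnetic moment is $\mathbf f_i$, which proves \eqref{e:an}.
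\end{proof}

\end{document}
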